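\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Claim}[Theorem]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Periodic orbits near symplectic extrema by minimization]
{Periodic orbits near symplectic extrema by finite-dimensional minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give an elementary proof of the Ginzburg--Kerman theorem on periodic
orbits near a Bott-nondegenerate symplectic extremum of a Hamiltonian. The
orbit is a minimum point of an explicit function on a compact
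finite-dimensional manifold. The argument applies to every energy level close
to the extremum and needs no topological hypotheses.
\end{abstract}

\maketitle

\section{Introduction}

The Weinstein--Moser theorem \cite{we1,mo1} provides periodic orbits on each
energy level near a nondegenerate extremum point of a Hamiltonian. In 2000,
Ginzburg and Kerman obtained a counterpart in which the point is replaced by
a submanifold. Let $H$ be a smooth function on a symplectic manifold
$(W,\Omega)$, with a Bott-nondegenerate extremum along a closed symplectic
submanifold $M$ of positive codimension.

\begin{Theorem}[{\cite[Theorem 1.2]{gk}}]
\label{thm:gk}
There is a sequence of levels of $H$, converging to $M$, each of which
carries a periodic orbit of the Hamiltonian flow.
\end{Theorem}

Our purpose is to prove this using only calculus and linear algebra. After
passing to a component of $M$ and replacing $H$ by $\pm H+\mathrm{const}$, we
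may assume that the extremum is a minimum and that $H|_M=0$. At a point of
$M$, the nonzero eigenvalues of the linearized Hamiltonian vector field have
the form $\pm ia$ with $a>0$. We call the numbers $a$ the \emph{normal
frequencies}, and write $a_{\min}$ and $a_{\max}$ for their least and
greatest values over $M$. The proof gives the following statement, which
contains Theorem~\ref{thm:gk}.

\begin{Theorem}
\label{thm:main}
For every sufficiently small $E>0$, the level $\{H=E\}$ carries a nonconstant
periodic orbit lying within distance $O(\sqrt E)$ of $M$. This orbit is
contractible in $W$ and has a period which tends to $2\pi/a_{\max}$ as
$E\to0$.
\end{Theorem}

The method is as follows. Take an arc of a trajectory on the given level and
close it up by a geodesic chord. To the symplectic area of the resulting loop
add a large multiple of the squared length of the chord. Then minimize over
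the initial point and over a compact interval of durations. We show that at a
minimum the chord has length zero.

\subsection{Earlier work}
The proof in \cite{gk} takes place on a Hilbert bundle of $H^{1/2}$-loops. It
involves a family of Darboux charts, a modification of the Hamiltonian, the
Palais--Smale condition and an infinite-dimensional linking argument. None of
these appears below.

Theorem~\ref{thm:gk} was later strengthened by methods based on holomorphic
curves. Under various conditions on $W$, periodic orbits were found on a
dense set of low levels in \cite{cgk} and on almost all low levels in
\cite{gg1,sc}. Lu \cite{lu} proved almost existence for arbitrary $W$.
Existence on every low level, with bounded period, is due to Ginzburg and
G\"urel \cite{gg2} and to Usher \cite{us}, who combine Floer homology with a
Sturm-type index estimate. Their main theorems carry hypotheses on $c_1(TW)$,
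which Theorem~\ref{thm:main} does not need; it was anticipated in \cite{gg2}
that such hypotheses are unnecessary. Perturbation methods also reach every
low level, and give multiplicity results that we do not recover, but they
require assumptions on how the normal frequencies vary along $M$; see
\cite{gi,ke}.

Several ingredients of our argument are classical. Finding closed orbits as
critical points of the action of nearly closed arcs is the generating
function technique used by Weinstein \cite{we2}, Moser \cite{mo2} and
Ginzburg \cite{gi} to perturb manifolds of periodic orbits. In that language,
our squared-length term selects a particular type of generating function. The
comparison of a low level with the linearized flow is taken from
\cite{we1,mo1,ke,gk}. On a convex hypersurface in $\R^{2n}$, Clarke \cite{cl}
obtained the orbit of least action as a minimizer, by a dual principle on a
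loop space. What we add is the observation that, with a large weight on the
squared length, the fastest normal modes become absolute minima of a function
of finitely many variables. They therefore persist even when they do not form
a manifold.

\subsection{Magnetic flows}
Theorem~\ref{thm:main} applies to the kinetic energy on $T^*M$ when the
standard symplectic form is twisted by a symplectic form on $M$. Thus a
charge in a nondegenerate magnetic field on a closed manifold has a
contractible periodic orbit at every small energy, as was first shown in this
generality in \cite{us}. Assenza, Benedetti and Macarini \cite{abm} have
recently extended this to all nonzero magnetic fields by a Lagrangian minimax
argument. Their orbits concentrate where the field is strongest, so in the
magnetic case the special role of the largest frequency is already present in
their work.

\section{The linearized flow and the variational problem}

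\subsection{The linearized flow}
Define the Hamiltonian vector field $X$ by $\Omega(\cdot,X)=dH$ and denote
its flow by $\varphi^t$. (The opposite sign convention only reverses time.)
Since $M$ is symplectic, $TW|_M=TM\oplus N$ with $N=(TM)^\Omega$. The Hessian
$h$ of $H$ along $M$ has kernel $TM$ and is positive definite on $N$.

The field $X$ vanishes on $M$, and its linearization $B$ satisfies
$\Omega(u,Bv)=h(u,v)$. Hence $B$ is zero on $TM$ and restricts to an
automorphism of $N$. This automorphism is skew-adjoint for $h$, because
$h(Bu,v)=\Omega(Bu,Bv)$. On $N$ put $A=(-B^2)^{1/2}$ and $J=BA^{-1}$. Then
$J^2=-1$, the operators $J$ and $A$ commute, and
$\Omega(u,Jv)=h(u,A^{-1}v)$ is an inner product. On $TM$ put $A=0$ and let
$J$ be any complex structure compatible with $\Omega$.

In this way $TW|_M$ becomes a Hermitian vector bundle. We write $i$ for $J$
and $\la u,v\ra=\Omega(u,iv)$ for the real inner product. The operator $A$ is
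Hermitian, and
\[
\Omega(u,v)=-\la u,iv\ra,\qquad h(u,v)=\la u,Av\ra,\qquad
D\varphi^t=e^{itA}\quad\text{on } TW|_M .
\]
The eigenvalues of $A$ on $N$ are the normal frequencies. Dividing $H$ by
$a_{\max}$, we assume from now on that
\[
0<a_{\min}\le a_{\max}=1 .
\]

Extend $\la\cdot,\cdot\ra$ to a Riemannian metric on $W$ and consider the
compact set
\[
S=\{v\in N \mid \la v,Av\ra=1\}.
\]
Uniformly in $v\in S$, the function $\rho\mapsto H(\exp\rho v)$ equals
$\rho^2/2+O(\rho^3)$ and has derivative $\rho+O(\rho^2)$. Let $\Sigma_\eps$
be the part of $\{H=\eps^2/2\}$ lying in a fixed thin tubular neighborhood of
$M$. For small $\eps>0$ it is a compact regular level which meets each normal
ray exactly once. Its points are therefore
\begin{equation}
\label{eq:z}
z_\eps(v)=\exp\big((\eps+O(\eps^2))\,v\big),\qquad v\in S .
\end{equation}

\subsection{The variational problem}
Fix a constant $c>0$ so large that the function
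\[
f(\theta)=\theta-\sin\theta+c\,(1-\cos\theta)
\]
satisfies
\begin{equation}
\label{eq:c}
f(\theta)>f(2\pi)=2\pi
\qquad\text{for all }\theta\ge\pi a_{\min},\ \theta\ne2\pi .
\end{equation}
Such a constant exists. For $\theta>2\pi$ we already have
$\theta-\sin\theta>2\pi$. For $\theta=2\pi-s$ with
$0<s\le2\pi-\pi a_{\min}$, the inequality reads $c>(s-\sin s)/(1-\cos s)$.
This quotient is bounded, since it is continuous on the interval and tends to
$0$ as $s\to0$.

Let $(z,T)\in\Sigma_\eps\times[\pi,3\pi]$. Since $|X|=O(\eps)$ on
$\Sigma_\eps$, the arc $\varphi^t(z)$, $0\le t\le T$, has length $O(\eps)$.
Its \emph{chord} is the shortest geodesic $\sigma\colon[0,1]\to W$ from $z$
to $\varphi^T(z)$. The arc followed by the reversed chord is a loop contained
in a small geodesically convex ball. Let $\Area(z,T)$ be the integral over
this loop of a primitive of $\Omega$ on the ball. The result does not depend
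on the ball or the primitive, because two such balls have convex
intersection. We define
\[
F\colon\Sigma_\eps\times[\pi,3\pi]\to\R,\qquad
F(z,T)=2\Area(z,T)+\frac c2\,\dist\big(z,\varphi^T(z)\big)^2 .
\]
A short geodesic depends smoothly on its end points, even where they
coincide, so $F$ is smooth. Its domain is compact, so $F$ attains its
minimum.

\section{An outline of the proof}

In both lemmas below, $\eps_k\to0$ is a sequence of positive numbers, and
$(z_k,T_k)$ is a point of $\Sigma_{\eps_k}\times[\pi,3\pi]$ with
$z_k=z_{\eps_k}(v_k)$, $v_k\in S$.

\subsection{Step 1}
We first locate the minima of $F$. They lie near the fastest normal modes of
the linearized flow.

\begin{Lemma}
\label{lemma:1}
If each $(z_k,T_k)$ is a minimum point of $F$, then along a subsequence
\begin{equation}
\label{eq:limit}
T_k\to2\pi\quad\text{and}\quad v_k\to v\in S,\quad\text{where } Av=v .
\end{equation}
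\end{Lemma}

\subsection{Step 2}
In general, a critical point of $F$ need not be a closed orbit. We show that
near these modes it is one.

\begin{Lemma}
\label{lemma:2}
If each $(z_k,T_k)$ is a critical point of $F$ and \eqref{eq:limit} holds,
then $\varphi^{T_k}(z_k)=z_k$ for all large $k$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each small $\eps$ choose a minimum point $(z,T)$ of $F$. By
Lemma~\ref{lemma:1}, $T\to2\pi$ as $\eps\to0$. Hence for small $\eps$ the
minimum point is interior, and so it is critical. If $\varphi^T(z)\neq z$ for
a sequence $\eps_k\to0$, then Lemma~\ref{lemma:1} yields a subsequence
contradicting Lemma~\ref{lemma:2}. Thus $z$ is $T$-periodic for all small
$\eps$. Its orbit is nonconstant because $\Sigma_\eps$ is regular,
contractible because it lies in a ball, and $O(\eps)$-close to $M$ by
\eqref{eq:z}.
\end{proof}

\section{Step 1}

\subsection{The leading term of $F$}
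Let $v\in S$ lie over $x\in M$. Write $v=\sum_j v^j$ as a sum of eigenvectors
of $A$ with distinct eigenvalues $a_j\in[a_{\min},1]$, so that
$\sum_j a_j|v^j|^2=1$. Set
\begin{equation}
\label{eq:F0}
\begin{split}
F_0(v,T)&=T\la v,Av\ra+\Omega(e^{iTA}v,v)+\frac c2\,|e^{iTA}v-v|^2\\
&=\sum_j f(Ta_j)\,|v^j|^2 .
\end{split}
\end{equation}
The first expression shows that $F_0$ is continuous on $S\times[\pi,3\pi]$.

\begin{Claim}
\label{claim:taylor}
$F(z_\eps(v),T)=\eps^2F_0(v,T)+O(\eps^3)$, uniformly on $S\times[\pi,3\pi]$.
\end{Claim}

\begin{proof}
Use geodesic normal coordinates $y\in T_xW$ centered at $x$. All estimates
are uniform in $x$, since $M$ is compact. The loop stays in a region
$|y|=O(\eps)$, where $X(y)=iAy+O(\eps^2)$. By \eqref{eq:z} and variation of
constants, the arc is $O(\eps^2)$-close in $C^1$ to
$t\mapsto\eps e^{itA}v$. The geodesic equation gives
$\ddot\sigma=O(|\dot\sigma|^2)=O(\eps^2)$, so the chord is $O(\eps^2)$-close
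in $C^1$ to the straight segment from $\eps v$ to $\eps e^{iTA}v$. In
particular, its squared length is $\eps^2|e^{iTA}v-v|^2+O(\eps^3)$.

By the Poincar\'e lemma, $2\Omega$ has a primitive of the form
$\Omega_x(y,dy)+O(|y|^2)$. Up to $O(\eps^3)$, we may therefore compute
$2\Area$ by integrating $\Omega_x(y,dy)$ along the linear arc and back along
the segment. The arc contributes
$\eps^2T\,\Omega(v,iAv)=\eps^2T\la v,Av\ra$, and the segment contributes
$\eps^2\,\Omega(e^{iTA}v,v)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:1}}
Since $Ta_j\ge\pi a_{\min}$ and $a_j\le1$, it follows from \eqref{eq:c} and
\eqref{eq:F0} that
\[
F_0(v,T)\ \ge\ 2\pi\sum_j|v^j|^2\ \ge\ 2\pi\sum_j a_j|v^j|^2\ =\ 2\pi .
\]
Equality holds throughout exactly when $Av=v$ and $T=2\pi$. This case occurs,
because $a_{\max}=1$. By Claim~\ref{claim:taylor}, the minimum points of $F$
then satisfy $F_0(v_k,T_k)\le2\pi+O(\eps_k)$. The sequence $(v_k,T_k)$ has a
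limit point in the compact set $S\times[\pi,3\pi]$, and $F_0=2\pi$ at this
point. This proves \eqref{eq:limit}. \qed

\section{Step 2}

\subsection{The first variation of $F$}
A vector $(u,\tau)\in T_z\Sigma_\eps\times\R$ moves the two ends of the chord
with velocities
\[
u\qquad\text{and}\qquad w=D\varphi^T(z)\big(u+\tau X(z)\big).
\]
Let $Y$ be the resulting variation field along the chord $\sigma$.

\begin{Claim}
\label{claim:dF}
We have
\[
dF(u,\tau)=2\int_0^1\Omega(\dot\sigma,Y)\,ds
+c\,\big(\la\dot\sigma(1),w\ra-\la\dot\sigma(0),u\ra\big).
\]
\end{Claim}

\begin{proof}
By Stokes' formula, when a piecewise smooth loop $\gamma$ moves with
variation field $Y$, its symplectic area changes at the rate
$\oint\Omega(Y,\dot\gamma)$. Along the arc $t\mapsto\varphi^{tT}(z)$,
$0\le t\le1$, the integrand is $\Omega(Y,TX)=T\,dH(Y)$. This vanishes, since
all the varied arcs lie in $\Sigma_\eps$. The reversed chord gives the first
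term of the formula. The second term comes from the first variation of the
energy $\frac12\int_0^1|\dot\sigma|^2ds$ of a geodesic, which equals half its
squared length.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:2}}
Suppose that, along a subsequence, the chords $\sigma_k$ have lengths
$\ell_k>0$. We will show that their limiting direction is orthogonal to every
vector.

Let $x_k$ and $x$ be the base points of $v_k$ and $v$, and work in one chart
around $x$. The chords shrink to $x$, with $|\dot\sigma_k|=\ell_k$ and
$\ddot\sigma_k=O(\ell_k^2)$. After passing to a further subsequence, we obtain
a unit vector $\xi\in T_xW$ such that
\[
\dot\sigma_k(s)/\ell_k\to\xi\qquad\text{uniformly in } s\in[0,1].
\]
By \eqref{eq:z}, $z_k=x_k+\eps_kv_k+O(\eps_k^2)$. Since $\nabla H$ and $X$
vanish at $x_k$, Taylor's formula gives
\begin{equation}
\label{eq:grad}
\nabla H(z_k)/\eps_k\to Av=v,\qquad X(z_k)/\eps_k\to iAv=iv .
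\end{equation}

Take any $\tau\in\R$ and any $u\in T_xW$ with $\la u,v\ra=0$. By the first
limit in \eqref{eq:grad}, there are vectors $u_k\in T_{z_k}\Sigma_{\eps_k}$
converging to $u$. Consider the variation $(u_k,\tau/\eps_k)$ at the point
$(z_k,T_k)$. Since $D\varphi^{T_k}(z_k)\to e^{2\pi iA}$, the second limit in
\eqref{eq:grad} shows that the velocity of the other end of the chord
converges to
\[
w=e^{2\pi iA}(u+\tau iv)=e^{2\pi iA}u+\tau iv .
\]
Short geodesics depend smoothly on their end points. Hence the fields $Y_k$
converge uniformly to the Jacobi field along the constant geodesic at $x$
with end values $u$ and $w$, which is $(1-s)u+sw$. We now divide the equation
$dF(u_k,\tau/\eps_k)=0$ by $\ell_k$ and pass to the limit in
Claim~\ref{claim:dF}. The result is
$\Omega(\xi,w+u)+c\la\xi,w-u\ra=0$, that is,
\begin{equation}
\label{eq:perp}
\la\xi,\eta\ra=0,\qquad\text{where }\ \eta=c\,(w-u)-i\,(w+u).
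\end{equation}

It remains to check that the vectors $\eta$ span $T_xW$ over $\R$. Split
$T_xW$ into mutually orthogonal complex eigenlines of $A$, one of which is
$\C v$.

The choices $(u,\tau)=(iv,0)$ and $(u,\tau)=(0,1)$ both give $w=iv$. They
yield $\eta=2v$ and $\eta=(1+ci)v$, respectively. These two vectors span
$\C v$, because $c>0$.

Let $L$ be any other line of the splitting, with eigenvalue
$a\in\{0\}\cup[a_{\min},1]$. For $u\in L$ and $\tau=0$ we have
$w=e^{2\pi ia}u$, and so
\[
\eta=2ie^{\pi ia}\,(c\sin\pi a-\cos\pi a)\,u .
\]
The factor in parentheses equals $-1$ for $a=0$ and $1$ for $a=1$. For
$a_{\min}\le a<1$ it is again nonzero, since by \eqref{eq:c}
\[
2\sin\pi a\,(c\sin\pi a-\cos\pi a)=f(2\pi a)-2\pi a>0 .
\]
Thus the vectors $\eta$ fill $L$.

Now \eqref{eq:perp} forces $\xi=0$, whereas $|\xi|=1$. This contradiction
proves Lemma~\ref{lemma:2}, and with it Theorems~\ref{thm:main}
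and~\ref{thm:gk}. \qed

\begin{Remark}
As explained in \cite[\S2.2]{gk}, the obstacle to a perturbative proof is
that the periodic orbits of the linearized flow need not form a manifold or
an orbifold. The argument above diagonalizes $A$ at only one point of $M$ at
a time. Crossings and resonances of the frequencies therefore play no role,
and no regularity of the set $\{v\in S\mid Av=v\}$ is required.
\end{Remark}

\end{document}
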